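# The crepant transformation conjecture in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_+$ and $X_-$ be smooth projective varieties or orbifolds with crepant birational morphisms to the same Gorenstein variety. We prove that their Gromov–Witten theories agree in every genus after analytic continuation and a symplectic transformation. The necessary convergence is proved, and no torus action, GIT presentation or semisimplicity is assumed. We deduce the Bryan–Graber identity of potentials for hard Lefschetz orbifolds, and Ruan's hyperkähler resolution conjecture in the projective case.

## 1. Introduction

### 1.1. Previous results

A main use of orbifold mirror theorems, such as those of Cheong, Ciocan-Fontanine and Kim [CCK], is to compare an orbifold with its crepant resolutions. Ruan conjectured that Gromov–Witten theory is invariant, up to analytic continuation, under crepant resolutions and flops. Precise versions are due to Bryan–Graber [BG], Coates–Iritani–Tseng [CIT] and Coates–Ruan [CR]. The main known cases are:

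- threefold flops [LR], ordinary flops in genus zero [LLQW], and simple flops in all genera [ILLW];
- toric orbifolds and certain complete intersections in them in genus zero [CIJ], with higher genus results in the toric case by semisimplicity [CI];
- particular non-toric families, including Hilbert–Chow morphisms [PT, N] and type D surface singularities [BM].

There are related comparisons for variation of GIT [GW, GYY] and for the small quantum cohomology of birational Calabi–Yau manifolds [Mc]. To my knowledge the general conjecture was open even in genus zero, as was the convergence needed to state it.

### 1.2. Definitions

An *orbifold* is a connected smooth proper Deligne–Mumford stack over $\mathbb C$ with projective coarse space and trivial generic stabilizer. Fix a normal projective variety $Z$ of dimension $n$ with $K_Z$ Cartier. A *crepant model* of $Z$ is an orbifold $X$ with a birational morphism $p:X\to Z$ such that $K_X=p^*K_Z$. Its twisted sectors have positive integer ages.

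For an orbifold $Y$, let $H_Y$ be its Chen–Ruan cohomology, with dual homogeneous bases $\phi_\alpha,\phi^\alpha$. Odd classes are included and Koszul signs are suppressed. *Degree* means half the Chen–Ruan degree, and $\deg z=1$. For an operator $a(z)$ put $a^\dagger(z)=a(-z)^*$, and call $a$ *unitary* if $a^\dagger=a^{-1}$. The fundamental solution is
$$M_Y(t)a=a+\sum_{d,k,\alpha}\frac{Q^d}{k!}\Big\langle\frac{\phi_\alpha}{-z-\psi},a,t,\dots,t\Big\rangle_{0,k+2,d}\phi^\alpha .$$

For $2g-2+m>0$ and $v_i\in H_Y[[z]]$, let $\langle v_1,\dots,v_m\rangle_g(t)$ be the ancestor correlator at $t$. In it $z$ is replaced by the classes $\bar\psi_i$ pulled back from $\overline{\mathcal M}_{g,m}$. For $q=-z+T$ with $T\in zH_Y[[z]]$, put
$$C_{g,m}(q)(v_1,\dots,v_m)=\sum_k\frac1{k!}\langle v_1,\dots,v_m,T^{\otimes k}\rangle_g(t).$$
These are the derivatives of Givental's ancestor potential. We write $\mathcal A_Y(t)$ for the whole collection.

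For a unitary power series $R(z)$, the value of $\widehat R\mathcal A$ at $Rq$ on $Rv_1,\dots,Rv_m$ is the usual sum over connected stable graphs. It has $C(q)$ at the vertices, $v_i$ at the legs, and the bivector
$$\frac{1-R(z)^{-1}R(-z')}{z+z'}$$
at the edges. This operation respects composition [Gi, PPZ].

For a crepant model $X$, set $Q^d=y^{p_*d}$. The coefficient of a monomial in $y$ is then in general an infinite sum. A *GW function* of $X$ is such a coefficient in an ancestor correlator, in an entry of $M_X$, or in a $t$-derivative of one of these, restricted to $t\in H^2_{CR}(X)$. In $M_X$ we first remove the factor $e^{-t'/z}$, where $t'\in H^2(X)$ is the untwisted part of $t$. By the divisor equation, a GW function is a formal power series in the $e^{t'\cdot d}$ and the twisted coordinates.

The values of all GW functions at a point $t_0$ define Taylor series $M_X(t_0+s)$ and $\mathcal A_X(t_0+s)$, formal in $y$ and $s\in H_X$.

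### 1.3. Results

**Theorem A.** *Let $X_\pm$ be crepant models of $Z$. There are a disc $\Delta$ about $0$, a loop $\ell$ in $\mathbb C^\times$ based at $u_0\in\Delta$, and analytic curves*
$$\gamma_\pm(u)=A_\pm\log u+b_\pm+O(u)\in H^2_{CR}(X_\pm,\mathbb C),$$
*with $A_\pm$ ample and $b_\pm$ untwisted, such that the following hold.*

1. *Every GW function of $X_\pm$, evaluated on $\gamma_\pm(u)$, converges on $\Delta$. These functions and $\gamma_\pm$ continue analytically along $\ell$.*

2. *There is a degree-preserving unitary isomorphism $U:H_+[z^{\pm1}]\to H_-[z^{\pm1}]$ over $\mathbb C$, commuting with $H^*(Z)$ and satisfying $U1=1+O(z^{-1})$, with the following property. For $u$ near $u_0$, let $t_-=\gamma_-(u)$ and let $t_+$ be the continuation of $\gamma_+(u)$ along $\ell$. Then*
$$U\,M_+(t_++s)=M_-(t_-+\varphi(s))\,R(s),\qquad \mathcal A_-(t_-+\varphi(s))=\widehat{R(s)}\,\mathcal A_+(t_++s)\tag{1.1}$$
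*for an invertible formal change of variables $\varphi$ over $\mathbb C[[y]]$ and a unitary $R\in\operatorname{Hom}(H_+,H_-)[[z,y,s]]$.*

3. *If $X_+$ is a variety, every GW function of $X_+$ or $X_-$ is a convergent power series in all its variables. The continuations above are then continuations of holomorphic functions on $H^2_{CR}$.*

The identities (1.1) say that $U$ identifies Givental's Lagrangian cones and that its quantization identifies the total descendant potentials up to a scalar. In particular, $d\varphi$ is an isomorphism of big quantum cohomology rings.

**Corollary B.** *Suppose that an ample class of $Z$ satisfies hard Lefschetz on $H_-$. Then $R$ is a constant graded isometry $U_0$, and the change of variables $t_++s\mapsto t_-+\varphi(s)$ is affine with linear part $U_0$. So all ancestor correlators agree after continuation. This applies to any two semismall crepant resolutions, in particular to every flop of smooth projective varieties.*

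*It also applies to a projective crepant resolution $Y$ of the coarse space of a Gorenstein orbifold $\mathcal X$ with $\operatorname{age}(g)=\operatorname{age}(g^{-1})$ on all sectors. In that case there is $c\in H^2(Y,\mathbb C)$ such that, after continuation to $c$,*
$$F_g^Y(c+s)=F_g^{\mathcal X}(U_0s)\quad\text{for all }g,$$
*up to terms of order at most $2$ in genus zero and a constant in genus one.*

**Corollary C.** *If $\mathcal X$ is a projective holomorphic symplectic orbifold and $Y$ is a projective crepant resolution of its coarse space, then $H^*(Y,\mathbb C)\cong H^*_{CR}(\mathcal X,\mathbb C)$ as graded rings.*

Corollary C is the projective case of Ruan's hyperkähler resolution conjecture [R]. It was known for special families, notably Hilbert schemes and generalized Kummer varieties [FG, FTV].

Three refinements in the literature are not proved here:

- that $U$ comes from a Fourier–Mukai equivalence;
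- that the numbers $e^{c\cdot d}$ are roots of unity;
- the transversality condition of [CIT, CR] in the absence of hard Lefschetz.

### 1.4. Method

We realize $X_\pm$ as fixed divisors of a $\mathbb C^\times$-orbifold $W\to Z$ with general fibre $\mathbb P^1$. Localization exhibits their theories as two blocks of the equivariant theory of $W$. Crepancy forces each block to have a single eigenvalue. These are the eigenvalues $\pm\sqrt{\lambda^2+4Q}$ of the general fibre, so the blocks are Galois conjugate.

The use of such a space follows Iritani [I2]. The localization argument follows Givental [Gi] and Coates–Givental–Tseng [CGT]. Ancestor localization, shift operators and monodromy of spectral blocks are combined in [O] to transfer Virasoro constraints to projective bundles, where the fibres are Fano.

Our $W$ comes from an arbitrary resolution, and nothing is known about convergence of its invariants. The main new step, in §§4–5, absorbs its Novikov series into a field of constants and produces linear differential equations with algebraic coefficients over that field. We then embed the field in $\mathbb C$.

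### 1.5. Standard facts

We use $M^\dagger M=1$, $M1=1-t/z+O(z^{-2})$, and, for divisor classes $\xi$,
$$z\partial_aM=-M\circ(a\star),\qquad(z\,\xi Q\partial_Q-\xi)M=-M\circ(\xi\star).\tag{1.2}$$

For a crepant model, an invariant with $m$ insertions vanishes unless their degrees add up to
$$(1-g)(n-3)-K_Z\cdot p_*d+m.\tag{1.3}$$
At each order in $y$ and in the components of $t$ of degree $<1$, this has two consequences.

**(D1)** Everything is polynomial in the components of $t$ of degree $>1$.

**(D2)** By the dilaton equation, $C_{g,m}(q)$ is homogeneous of degree $2-2g-m$. It is a polynomial in finitely many coordinates of $q$ and the inverse of the coefficient of $z\cdot1$. Its $q$-derivatives are given by further insertions. So the values of all $C_{g,m}$ with $m\ge1$ at one point determine $\mathcal A$ by finite formulas.

## 2. The cobordism

Let $\mathbb T=\mathbb C^\times$, with equivariant parameter $\lambda$.

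**Lemma 2.1.** *There is a $\mathbb T$-orbifold $W$ with an invariant morphism $\pi:W\to Z$ and disjoint fixed divisors $D_\pm\cong X_\pm$ such that:*

- *the normal bundle $N_\pm$ has weight $\pm1$, and its underlying line bundle is the square of a $Z$-ample line bundle from the coarse space;*
- *over a dense open $Z^\circ\subset Z$, we have $(W,D_+,D_-)=Z^\circ\times(\mathbb P^1,0,\infty)$.*

*Proof.* The coarse space of $X_\pm$ is the blowup of an ideal $I_\pm\subset\mathcal O_Z$. Choose an effective Cartier divisor $B$ containing both $V(I_\pm)$ and the images of both stacky loci. Put $Z^\circ=Z\setminus B$, and replace $I_\pm$ by $(I_\pm\mathcal O(-B))^2$. Let $N_\pm=I_\pm\mathcal O_{X_\pm}$.

Let $v$ be the coordinate on $\mathbb P^1$, and let $\overline W$ be the blowup of $Z\times\mathbb P^1$ along $(I_+,v)$ and $(I_-,v^{-1})$. Over $v\neq\infty$, the open set where $I_+$ generates the exceptional ideal is the coarse space of $\operatorname{Tot}(N_+)$. The same holds at the other end. Gluing the stacks $\operatorname{Tot}(N_\pm)$ along $Z^\circ\times\mathbb C^\times$ gives a smooth $\mathbb T$-stack $W^\circ$ whose coarse space is open in $\overline W$.

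It remains to compactify. The frame bundle $P$ of $W^\circ$ is affine over this coarse space. Choose a $GL_{n+1}\times\mathbb T$-equivariant coherent subsheaf generating its algebra, and extend it equivariantly to a coherent sheaf $\mathcal V$ on $\overline W$. Let $\overline P$ be the closure of $P$ in $\operatorname{Proj}\operatorname{Sym}(\mathcal V\oplus\mathcal O)$.

The relative GIT stack $[\overline P^{ss}/GL_{n+1}]$ has a projective good moduli space and contains $W^\circ$ in its properly stable locus. Apply Kirwan's partial desingularization in the form of [ER], followed by functorial resolution of singularities. Both are canonical, hence $\mathbb T$-equivariant, and both leave $W^\circ$ unchanged. The result is $W$. Nothing is added over $Z^\circ$, because $W^\circ$ is proper there. ∎

Put $D=D_++D_-$. It is nef over $Z$ and descends to a Cartier divisor on the coarse space. A connected $\pi$-contracted curve of $D$-degree zero is disjoint from $D$. Choose an ample class $L$ on $Z$ such that $A_\pm=N_\pm+L$ are ample. Then $A=D+L$ is nef.

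From now on $H_W$ is equivariant Chen–Ruan cohomology, a free $\mathbb Q[\lambda]$-module with a perfect pairing. Fix a homogeneous basis containing $1$, with formal coordinates $\tau$. When treating either sign we write $X=X_\pm$, $N=N_\pm$, $\nu=\pm\lambda$ and $i:X\to W$.

## 3. Localization

Let $\mathcal R=\mathbb Q(\sqrt{-1})[\lambda^{\pm1/2}][[Q,\tau]]$. Each coefficient of $M_W(\tau)$ is rational in $z$, and we expand it at $z=0$. For a fixed component $F$, the superscript "tw" denotes its theory twisted by the inverse Euler class of its normal bundle.

**Proposition 3.1.** *There are $\tau_F\equiv0\bmod(Q,\tau)$ and a unitary power series $\rho(z)=(\rho_F)_F$ such that*
$$i_F^*M_W(\tau)=M_F^{tw}(\tau_F)\rho_F,\qquad \mathcal A_W(\tau)=\widehat{\rho^{-1}}\bigoplus_F\mathcal A_F^{tw}(\tau_F).$$

*Proof.* We use virtual localization [GP, L]. Call a component of a fixed stable map *moving* if it does not map into $W^{\mathbb T}$. It is rational, has at most two special points, and has nonzero cotangent weights there. A *vertex* is a maximal connected union of the other components.

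A node joining a vertex to a moving component has nonzero smoothing weight, so it persists on the fixed locus. By the normalization sequence, the localization contribution factors at such a node. The factors are joined by the inverse twisted pairing and $(-\psi-\psi')^{-1}$. For a twisted node, its order cancels between the smoothing and gluing factors, as in [CCK, §3.3].

Let $\langle\!\langle\cdots\rangle\!\rangle$ denote genus zero correlators of $W$, summed over degrees and insertions of $\tau$. A prime means that we keep only the fixed loci where the markings carrying denominators lie on moving components. Define power series
$$\epsilon(z)=\sum\phi^\alpha\Big\langle\!\!\Big\langle\frac{\phi_\alpha}{-z-\psi}\Big\rangle\!\!\Big\rangle',\qquad l(z)b=b+\sum\phi^\alpha\Big\langle\!\!\Big\langle\frac{\phi_\alpha}{-z-\psi},b\Big\rangle\!\!\Big\rangle',$$
$$E(z,z')=\sum\phi^\alpha\otimes\phi^\beta\Big\langle\!\!\Big\langle\frac{\phi_\alpha}{-z-\psi},\frac{\phi_\beta}{-z'-\psi}\Big\rangle\!\!\Big\rangle',$$
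where we identify localized $H_W$ with $\bigoplus H_F$. We never need to compute them.

In an ancestor correlator of $W$, keep the vertices that survive stabilization to $\overline{\mathcal M}_{g,m}$. The rest of the curve consists of rational trees, which form tails, legs and edges. So the correlator is a sum over stable graphs with legs $l$ and edges $E$. Its vertices are twisted descendant correlators with background $\mathbf t(z)=\tau+\epsilon(z)$.

Let $S=\bigoplus M_F^{tw}(\tau_F)^{-1}$, and let $[\ ]_+$ denote the part regular in $z$. By the formal implicit function theorem, choose the $\tau_F$ so that
$$T=[S(\mathbf t-(\tau_F)_F)]_+$$
has no constant term. The comparison of $\psi$ with $\bar\psi$ [KM; CG, Appendix 2] turns the vertices into $\mathcal A_F^{tw}(\tau_F)$ at $-z+T$. It turns the legs into $\rho:=[Sl]_+$ and the edges into $E'=[(S\otimes S)E]_+$.

We identify these data in genus zero. Recall that the two-point descendant function, including its unstable term, is $(S(z)a,S(z')b)/(z+z')$. At a vertex this also holds with background $\mathbf t$, since $k$ insertions of $T$ exceed $\dim\overline{\mathcal M}_{0,k+2}$. Taking residues gives
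$$(a,c(-z))+\Big\langle\!\!\Big\langle\frac a{z-\psi},c(\psi)\Big\rangle\!\!\Big\rangle^{tw}_{\mathbf t}=\big(S(z)a,[Sc]_+(-z)\big).$$

Now localize the correlators of $W$, separating the cases where a descendant marking lies on a moving component or on a vertex. With $S_W=M_W^{-1}$, we obtain
$$(S_W(z)a,b)=(S(z)a,\rho(-z)b),\qquad[-zM_W1]_+=-z+\mathbf t,$$
$$\frac{(S_W(z)a,S_W(z')b)-(S(z)a,S(z')b)}{z+z'}=\big(S(z)a\otimes S(z')b,E'(-z,-z')\big).$$
The first identity gives $\rho=SM_W$, which is unitary. The second gives $-z+T=-z\rho1$. The third says that $E'$ is the edge bivector of $\rho^{-1}$. ∎

For $F=X$ we remove the twist. Put
$$\Theta=(\nu+N)^{-1/2}\exp\Big(\frac1z\int_0^N\log\Big(1+\frac s\nu\Big)ds+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac z{\nu+N}\Big)^{2k-1}\Big).$$
Give the untwisted theory of $X$ the Novikov variables $Q^d\nu^{-N\cdot d}$. Quantum Riemann–Roch [CG, T] says that $\Theta$ maps the twisted Lagrangian cone to the untwisted one. Its quantization does the same for total descendant potentials, up to a scalar. No other Bernoulli terms occur, because $N$ comes from the coarse space.

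The tangent spaces of these cones are the spaces $M(t)H_X[[z]]$. Hence $\Theta M_X^{tw}(\tau_X)=M_X(\sigma^\circ)r'$ for some $\sigma^\circ$ and some unitary power series $r'$. The ancestor–descendant formula [Gi, CG] then gives $\mathcal A_X(\sigma^\circ)=\widehat{r'}\mathcal A_X^{tw}(\tau_X)$. This computation is formal in $Q,\tau,\lambda^{-1}$, and homogeneity puts all coefficients in $\mathcal R$.

With $r=r'\rho_X$ we have
$$\Theta\,i^*M_W=M_X(\sigma^\circ)\,r,\qquad rr^\dagger=1.\tag{3.1}$$
In Proposition 3.1 we may replace $(\mathcal A_X^{tw},\rho_X)$ by $(\mathcal A_X(\sigma^\circ),r)$. Comparing (1.2) on the two sides of (3.1) gives
$$r(0)\circ(a\star)=(\partial_a\sigma^\circ\star)\circ r(0),\qquad r(0)\circ(\xi\star)=\big((i^*\xi+\xi Q\partial_Q\sigma^\circ)\star\big)\circ r(0).\tag{3.2}$$

## 4. The two blocks are conjugate

Fix a polarization of $W$. Consider series $\sum c_\beta\kappa^\beta$ over $\mathbb Q(\sqrt{-1})$, indexed by the lattice of curve classes in $H_2(W,\mathbb Q)$, with finitely many terms of degree below any bound. Let $K$ be their fraction field. Rewrite all series by the substitution
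$$Q^\beta=\kappa^\beta\lambda^{D\cdot\beta}u^{A\cdot\beta}y^{\pi_*\beta}.\tag{4.1}$$
The Novikov variables of $X$ become $\kappa^du^{A_\pm\cdot d}y^{p_*d}$.

Put $x=\lambda u$ and $\theta=u\partial_u$. The phrase *at the origin* means at $y=\tau=0$, where $Q^\beta=\kappa^\beta x^{D\cdot\beta}$. For a ring $B$ put
$$B^\flat=B((\lambda^{1/2}))((z))[[y,\tau]].$$
Call a series from §3 *bounded* if after (4.1) it lies in $K[[u]]^\flat$. Products of bounded series are the same in the old and new completions, so identities between them pass from one to the other.

The invariants of $W$ are polynomial in $\lambda$. Hence its quantum products and ancestor correlators lie in $K[u]^\flat$. At the origin, its quantum products have entries in $K[[\lambda,x]]$.

Let $\kappa_0$ be the monomial of the general fibre of $\pi$, and put
$$\delta=\sqrt{1+4\kappa_0u^2},\qquad\eta=\delta-1-\log\frac{1+\delta}2 .$$
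Then $\theta\eta=\delta-1$.

**Lemma 4.1.** *At the origin, the $H^0$-component of $\sigma^\circ$ is $\nu\eta$. The spaces $H_\pm$ have the same dimension $h$, and*
$$\chi(\mu):=\det(\mu-A\star)=(\mu^2-\lambda^2\delta^2)^h\,g(\mu),$$
*where $g\in K[[\lambda,x]][\mu]$ is monic, say of degree $m$, and lies in the ideal $(\mu,x)^m$.*

*Proof.* At the origin $L\star$ is the nilpotent cup product, so $\chi$ is also the characteristic polynomial of $D\star$. By the divisor equation, $D\star\equiv D\cup\bmod x$. The class $D$ restricts to $\nu+N$ on $X$ and to zero on the other fixed components. So, with $h_\pm=\dim H_\pm$,
$$\chi|_{x=0}=(\mu-\lambda)^{h_+}(\mu+\lambda)^{h_-}\mu^m,\tag{4.2}$$
and $\ker(D\cup)$ is a direct summand of rank $m$. In a basis adapted to it, $m$ columns of $\mu-D\star$ lie in $(\mu,x)$. Thus $\chi\in(\mu,x)^m$.

The class $\sigma^\circ$ is even, so it is a scalar $a$ plus classes of degree $\ge1$. By (1.3), at $y=0$ the classes of positive degree form a nilpotent ideal for $\star_{\sigma^\circ}$. By (3.2), $(\mu-\nu-\theta a)^{h_\pm}$ divides $\chi$.

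Restriction to a general fibre is a surjection of quantum rings at the origin. Indeed, over $Z^\circ$ the moduli spaces of contracted genus zero maps are products of $Z^\circ$ with those of $\mathbb P^1$. On $\mathbb P^1$ we have $D\star D=\lambda^2+4\kappa_0x^2$. Therefore $\chi(\nu\delta)=0$, and (4.2) forces $\nu\delta=\nu+\theta a$.

At $u=0$ no nonconstant curve that contributes meets $D$, so $i^*M_W=i^*$. Hence
$$\sigma^\circ|_{u=0}=\sigma_*:=-\int_0^N\log(1+s/\nu)\,ds.\tag{4.3}$$
It follows that $a=\nu\eta$.

The polynomial $\mu^2-\lambda^2-4\kappa_0x^2$ is irreducible over the fraction field of $K[[\lambda,x]]$. So it divides $\chi$ at least $\max(h_+,h_-)$ times, and (4.2) gives $h_+=h_-$. It does not lie in the prime ideal $(\mu,x)$, whose powers are primary. Hence $g\in(\mu,x)^m$. ∎

Since $x=\lambda u$, the lemma shows that $\lambda^{-m}g(\pm\lambda\delta)$ lies in $K[u,\delta][[\lambda]]$ and equals $(\pm1)^m$ at $u=0$. Let $d_\pm$ be its value at $\lambda=0$. Define
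$$\mathscr O=K[u,\delta,(\delta d_+d_-)^{-1}]\subset K[[u]].$$
This Noetherian ring is stable under $\theta$. It has an involution $\iota:\delta\mapsto-\delta$ over $K[u]$, which commutes with $\theta$. The inverses of $g(\pm\lambda\delta)$ are bounded and lie in $\mathscr O((\lambda))$.

**Proposition 4.2.** *The projectors $\Pi_\pm=r_\pm^\dagger r_\pm$ have entries in $\mathscr O^\flat$, and $\iota\Pi_+=\Pi_-$.*

*Proof.* By (3.1) and (1.2),
$$\Pi^2=\Pi,\qquad z\theta\Pi=[A\star,\Pi].$$
At $z=y=\tau=0$, $\Pi$ is the spectral projector $\Pi_0$ of $A_0=(A\star)|_{y=\tau=0}$ for the eigenvalue $\nu\delta$. This is a polynomial in $A_0$, the coefficients of $g$, $(\nu\delta)^{\pm1}$ and $g(\nu\delta)^{-1}$.

Determine the other coefficients in $z,y,\tau$ recursively. The first equation gives their diagonal blocks with respect to $\Pi_0$. The second gives their off-diagonal blocks, on which inverting $\operatorname{ad}A_0$ requires only the same denominators. So all coefficients are bounded and lie in $\mathscr O((\lambda))$. The involution exchanges the two recursions. ∎

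## 5. Differential equations over $K$

Put $\sigma=\sigma^\circ-\nu\eta$. This shift does not change $\mathcal A_X$. Define
$$f=e^{\nu\eta/z}\,\Theta\,i^*M_W=M_X(\sigma)\,r.\tag{5.1}$$
Then $ff^\dagger=1$ and $f^\dagger f=\Pi$. With $\partial_Ly^d=(L\cdot d)y^d$, we have
$$(z\theta-A_\pm)f=f\circ(\nu\delta-A\star),\quad z\partial_af=-f\circ(a\star),\quad(z\partial_L-L)f=-f\circ(L\star).\tag{5.2}$$

**Lemma 5.1.** *At the origin, for each basis element $a$,*
$$i^*M_Wa=\sum_\beta\frac{Q^\beta P_\beta}{\prod_{j=1}^{D\cdot\beta}(\nu+N-jz)},\qquad P_\beta\in H_X[\lambda,z^{\pm1}].$$

*Proof.* Localize. If the descendant marking lies on a vertex, $\psi$ is nilpotent and the only pole is $z=0$.

Otherwise the marking lies on a moving component, whose coarse curve meets $D$ there to some order $j$. Since $D$ is nef over $Z$, we have $1\le j\le D\cdot\beta$. The weights determine $j$, so it is locally constant. The $j$-th derivative of the equation of $D$ trivializes a line bundle with equivariant Chern class $\operatorname{ev}^*(\nu+N)+j\psi$. Thus $(-z-\psi)^{-1}=j/(\nu+N-jz)$ on this locus.

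So $P_\beta$ is a Laurent polynomial in $z$. Its expansion at $z=\infty$ consists of non-localized classes, so it is polynomial in $\lambda$. ∎

Give a monomial $\phi\,z^a\lambda^bu^k\kappa^\beta$ the *degree* $\deg\phi+a$ and the *weight* $\deg\phi+a+b$.

**Lemma 5.2.** *At the origin, all terms of $\nu^{1/2}f(a)$ have degree $\ge0$ and weight $\ge0$. All terms of $\sigma$ have weight $\ge1$, and all terms of $c:=\nu^{1/2}r1$ have weight $\ge0$.*

*Proof.* The components of $\sigma$ have degree $\ge1$. So by (1.3), $M_X(\sigma)$ does not lower degree. This proves the assertion on degrees.

The series $\nu^{1/2}\Theta e^{\nu\eta/z}$ and $\lambda^k/\prod_{j\le k}(\nu+N-jz)$ have weight zero. Suppose some $P_\beta$ has a nonzero part $P'_\beta$ of weight $-e<0$. For this $e$, choose $\beta$ with $k=D\cdot\beta$ minimal. The coefficient of $\kappa^\beta u^k$ in the weight $-e$ part of $\nu^{1/2}f(a)$ is then
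$$(\pm1+\text{terms of positive degree})\,P'_\beta .$$
Since $P'_\beta$ is polynomial in $\lambda$, its finitely many terms all have negative degree. The lowest of them contradict the assertion on degrees.

For the last claims, use $\nu^{1/2}f(1)=M_X(\sigma)c$ and induct on the power of $u$. At $u=0$, $\sigma_*$ has weight $1$, the term $c_0$ has weight $0$, and $c_0(0)=(1+N/\nu)^{-1/2}$. By (1.3), $M_X(t)$ does not lower weight when $t$ has weight $\ge1$. Comparing coefficients of $u^k$ therefore shows that
$$e^{-\sigma_*/z}\,(c_k-\sigma_kc_0/z)$$
has weight $\ge0$. Cancel the exponential and take the residue at $z=0$. This shows that $\sigma_k$ has weight $\ge1$, and then $c_k$ has weight $\ge0$. ∎

Let $\mathscr D\subset K[[u]]$ be the union of all finitely generated $\theta$-stable $\mathscr O$-submodules. It is a ring. Its elements are exactly the components of power series solutions of finite systems
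$$\theta Y=BY,\qquad B\in\operatorname{Mat}(\mathscr O).\tag{5.3}$$

**Proposition 5.3.** *The entries of $f$ lie in $\mathscr D^\flat$.*

*Proof.* First work at the origin. Put $w=z/\lambda$, $\mathscr B=\mathscr O[[\lambda,w]]$ and $\widehat{\mathscr B}=K[[u]][[\lambda,w]]$. By Lemma 5.2, the vectors $f_a=\nu^{1/2}f(a)$ lie in
$$\Lambda=\bigoplus_\alpha\widehat{\mathscr B}\;z^{-\lfloor\deg\phi_\alpha\rfloor}\phi_\alpha .$$
Let $V$ be their span over $\mathscr B[z^{-1}]$. The operator $\nabla=\theta-A_\pm/z$ preserves $\Lambda$, and by (5.2) it preserves $V$.

The pairing $[v,v']=(v(-z),v'(z))$ maps $\Lambda\times\Lambda$ into $z^{-n}\widehat{\mathscr B}$. By Proposition 4.2, $[f_a,f_b]=\nu(a,\Pi b)$ has coefficients in $\mathscr O$. Hence for $v\in V\cap\Lambda$,
$$[f_a,v]\in\mathscr B[z^{-1}]\cap z^{-n}\widehat{\mathscr B}=z^{-n}\mathscr B .$$
The map $v\mapsto([f_a,v])_a$ is injective because $ff^\dagger=1$. Since $\mathscr B$ is Noetherian, $V\cap\Lambda$ is a finitely generated $\mathscr B$-module. It is also $\nabla$-stable.

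Expand a finite set of its generators in $\lambda,w$. Their coefficients up to any fixed order span a finitely generated $\theta$-stable $\mathscr O$-module. So all coefficients of $f_a$ lie in $\mathscr D$.

The last two equations of (5.2) determine the higher coefficients in $y,\tau$ by algebraic recursion. For $y^d$ one inverts $(L\cdot d)z$ plus a nilpotent operator. This preserves $\mathscr D((\lambda^{1/2}))((z))$. ∎

We next isolate the higher genus data of each block. Put $P=\Pi|_{z=0}$ and
$$G=\big(P\Pi+(1-P)(1-\Pi)\big)\big(1-(P-\Pi)^2\big)^{-1/2}.$$
This is the Kato–Sz.-Nagy intertwiner. It is a unitary power series over $\mathscr O^\flat$ with $G\Pi=PG$.

Let $\mathcal C_\pm$ be the correlators of $\widehat G_\pm\mathcal A_W$ at $-zG_\pm1$, with at least one input and all inputs in $\operatorname{im}P_\pm$. They are finite graph sums, so they lie in $\mathscr O^\flat$ and satisfy $\iota\mathcal C_+=\mathcal C_-$.

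The operator $G\rho^{-1}$ maps the $X$-block to $(\operatorname{im}P)[[z]]$ and the other blocks to $(\ker P)[[z]]$. These are orthogonal, so its edge bivector does not join the $X$-block to any other. Proposition 3.1 gives
$$\mathcal A_X(\sigma)=\widehat{rG^{-1}}\,\mathcal C\quad\text{at }q=-z\,r1.\tag{5.4}$$

**Proposition 5.4.** *There is $0\ne e\in u\mathscr D$ with the following properties, where $\mathscr E=\mathscr D[e^{-1}]$ and $\sigma_0=\sigma|_{y=\tau=0}$.*

1. *The entries of $\sigma$, $r$ and $M_X(\sigma)$ lie in $\mathscr E^\flat$.*
2. *The equation $\sigma(\tau)=\sigma_0+s$ has a solution $\tau(s)$ over $\mathscr E((\lambda^{1/2}))[[y,s]]$ vanishing at $y=s=0$.*
3. *All Taylor coefficients of $M_X$ and of the ancestor correlators, at $\sigma_0$ and at its degree one part $\sigma_0^{(1)}$, lie in $\mathscr E((\lambda^{1/2}))$.*

*Proof.* At the origin, Lemma 5.2 and (1.3) show that $M_0=M_X(\sigma_0)$ is bounded and has the form $1+\sum_{k=1}^nM^{(k)}z^{-k}$. The condition that $f^\dagger M_0$ be regular at $z=0$ is a finite linear system for the $M^{(k)}$ over $\mathscr D((\lambda^{1/2}))$.

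Its solution is unique. Indeed, if $Y=O(z^{-1})$ and $f^\dagger Y$ is regular, then $M_0^{-1}Y=rf^\dagger Y$ is both regular and $O(z^{-1})$, so it vanishes. By Cramer's rule, inverting the leading $\lambda$-coefficient of one determinant puts $M_0$ and $r_0=M_0^{-1}f|_{y=\tau=0}$ in $\mathscr E^\flat$.

Away from the origin,
$$M_0^{-1}fr_0^\dagger=(M_0^{-1}M_X(\sigma))\,(rr_0^\dagger)$$
is the Birkhoff factorization of a series congruent to $1$ modulo $(y,\tau)$. Its factors are computed recursively by multiplication and truncation in $z$. We read off $\sigma$ from $M_X(\sigma)1$. This proves (1).

By (3.2), $\partial_a\sigma=i^*a$ at $u=y=\tau=0$. After inverting $\lambda$, the map $i^*$ is onto. So some maximal minor of $d\sigma$ is nonzero. Invert its leading coefficient too. The formal inverse function theorem gives (2).

Finally, invert the leading coefficient of the $H^0$-component of $r_0(0)1$. By Lemma 5.2 this component and its inverse are bounded, and so are both sides of (5.4). Substitute $\tau(s)$ in (5.1) and (5.4). Use (D2) to move to $q=-z$, and (D1) to move from $\sigma_0$ to $\sigma_0^{(1)}$. This proves (3). We take one $e$ for both signs. ∎

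By Lemma 5.2 and (4.3), $\sigma_0^{(1)}$ has coefficients in $uK[[u,\lambda]]$. We may therefore set $\lambda=0$ in the Taylor coefficients at $\sigma_0^{(1)}$. The results lie in $\mathscr E\cap K[[u]]$.

## 6. Analytic continuation

The field $K$ has the cardinality of the continuum. Fix an abstract embedding $K\subset\mathbb C$ over $\mathbb Q(\sqrt{-1})$. No continuity is needed. At each order in $u$, a GW function evaluated at $\sigma_0^{(1)}|_{\lambda=0}$ is a polynomial over $\mathbb Q$ in finitely many $\kappa^d$ and coefficients of $\sigma_0^{(1)}$.

Choose $b_\pm\in H^2(X_\pm,\mathbb C)$ with $\exp(b_\pm\cdot d)=\kappa^d$, and define
$$\gamma_\pm(u)=A_\pm\log u+b_\pm+\sigma^{(1)}_{\pm,0}\big|_{\lambda=0}.$$

The systems (5.3) have at most a simple pole at $u=0$, so their formal power series solutions converge. Their other singularities lie in one fixed finite set, the zeros of $\delta^2d_+d_-$.

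Choose $\Delta$ so that $\Delta\setminus0$ avoids this set and the zeros of $e$. Choose $\ell$ so that $\delta$ changes sign along it. Perturb it to avoid the finite set and the zeros of the continuation of $e$. Every element of $\mathscr E$ then continues along $\ell$. **This proves Theorem A(1).**

Denote continuation along $\ell$, applied coefficientwise, by a tilde. It is a ring homomorphism, commutes with $\theta$, and restricts to $\iota$ on $\mathscr O$. Put
$$F_\pm=e^{-(A_\pm\log u+b_\pm)/z}f_\pm,\qquad U=F_-\widetilde F_+^\dagger,\qquad R=r_-\widetilde r_+^{\,\dagger}.$$
Since $\widetilde\Pi_+=\Pi_-$, both $U$ and $R$ are unitary, and
$$U\widetilde F_+=F_-.\tag{6.1}$$

**Proposition 6.1.** *$U$ is independent of $u,\tau,y$ and $\lambda$. It commutes with $H^*(Z)$ and preserves degree. In particular, it is a Laurent polynomial in $z$.*

*Proof.* **Step 1: the variables $u,\tau,y$.** By (5.2), $\widetilde F_+$ and $F_-$ satisfy the same equations
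$$z\theta F=F\circ(-\lambda\delta-A\star),\qquad z\partial_aF=-F\circ(a\star).$$
Quantum multiplication is self-adjoint, so $\theta U=\partial_aU=0$. The last equation of (5.2) gives $z\partial_LU=[L,U]$. As $\operatorname{ad}L$ is nilpotent, $U$ is independent of $y$.

We may now work at the origin. There $F_\pm$ are $H^*(Z)$-linear, because only $\pi$-contracted curves contribute. Hence so is $U$.

**Step 2: homogeneity.** Let $\xi=c_1^{\mathbb T}(W)-D$. It restricts to $-K_Z$ on $X_\pm$ and has degree zero on the general fibre. The vector $F_\pm(a)$ is homogeneous of weight $\deg a-\frac12$ if we now give $\kappa^\beta$ the weight $\xi\cdot\beta$.

Put $\mathrm{Gr}=z\partial_z+\lambda\partial_\lambda+\deg$, with $u$ and $\kappa$ fixed. The divisor equation for $\xi$ turns this homogeneity into
$$(\mathrm{Gr}-K_Z/z)F_\pm(a)=F_\pm\big((\deg a-\tfrac12)a+z^{-1}\xi\star a\big).$$
This equation is $K$-linear, so it survives the embedding and the continuation. By (6.1), $U$ commutes with $\mathrm{Gr}-K_Z/z$, and hence with $\mathrm{Gr}$. It remains to prove that $\partial_\lambda U=0$.

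**Step 3: the shift operator.** We adapt the computation of [I1]. Let $\mathsf S$ be the substitution $\lambda\mapsto\lambda+z$ in matrix entries, with $x$ fixed.

Let $\widehat W\to\mathbb P^1$ be the $W$-bundle obtained by clutching with the $\mathbb T$-action. It has an action of $\mathbb T\times\mathbb C^\times$. Choose conventions so that the tangent weight at $0$ is $z$, and the fibres over $0$ and $\infty$ have equivariant parameters $\lambda$ and $\lambda+z$.

Define $(b,\mathbb Sa)$ as the generating series of two-point genus zero invariants of $\widehat W$ in section classes contracted in $Z$. Here $b$ and $a$ are pushed forward from the fibres over $0$ and $\infty$. Classes are measured from the constant section in $D_+\times\mathbb P^1$.

The invariants are polynomial in $\lambda,z$. The divisor $D\times\mathbb P^1$ plus a fibre is nef over $Z$, so the $D$-degrees are bounded below. Thus $\mathbb S$ has entries in $K[u^{\pm1}]((\lambda))[[z]]$, and $\widetilde{\mathbb S}=\mathbb S$.

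A fixed map has one horizontal component, which lies in the subbundle associated with a fixed component $F$. Its remaining components lie over $0$ and $\infty$. Summing their contributions gives $M_W(-z)b$ and $\mathsf S(M_W)a$ respectively. By unitarity,
$$i_F^*M_W\,\mathbb S=\mathcal S_F\,\mathsf S(i_F^*M_W),$$
where $\mathcal S_F$ is the contribution of the horizontal component.

We need $\mathcal S_F$ only for $F=D_\pm$. There the horizontal twisted curves are parametrized by the inertia stack of $X_\pm$ [CCK, §3.3]. The normal bundle of $D_\pm\times\mathbb P^1$ is $N_\pm\boxtimes\mathcal O(\mp1)$. Taking the inverse Euler class of its cohomology, relative to the twisted pairing, gives
$$\mathcal S_+=\lambda+N_+,\qquad\mathcal S_-=\frac{\kappa_0x^2}{-\lambda+N_--z}.$$

The functional equation of the Gamma function, applied to Stirling's series, gives
$$(\nu+N)\Theta(\nu)=(1+z/\nu)^{N/z}\exp\Big(\frac1z\int_\nu^{\nu+z}\log s\,ds\Big)\Theta(\nu+z).$$
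At fixed $x$ we also have $\partial_\lambda(\lambda\eta)=-\log\frac{1+\delta}2$. Put $\mu_\pm=\lambda(1\pm\delta)/2$, so that $\mu_+\mu_-=-\kappa_0x^2$. Combining these formulas gives
$$F_\pm\mathbb S=\varsigma_\pm\,(1+z/\lambda)^{-L/z}\,\mathsf S(F_\pm),\qquad \varsigma_\pm=\mu_\pm\exp\sum_{k\ge1}\frac{z^k}{(k+1)!}\,\partial_\lambda^k\log\mu_\pm,$$
with derivatives at fixed $x$.

Since $\partial_\lambda\log\mu_\pm=\pm(\lambda\delta)^{-1}$, we have $\varsigma_\pm\in\mathscr O^\flat$ and $\iota\varsigma_+=\varsigma_-$. Continue the equation for $F_+$ and compare it with that for $F_-$ using (6.1). This gives $\mathsf S(U)=U$. As $\mathsf S-1=(1+O(z))\,z\partial_\lambda$, we conclude that $\partial_\lambda U=0$. ∎

## 7. End of the proof of Theorem A

**Part (2).** By the divisor equation,
$$F_\pm=M_\pm(A_\pm\log u+b_\pm+\sigma_\pm)\,r_\pm,$$
where $M_\pm$ now has Novikov variable $y$. Substitute in (6.1) the continuation of the series $\tau(s)$ for $X_+$, and put $\varphi(s)=\sigma_-(\widetilde\tau(s))-\sigma_{-,0}$.

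This gives the first identity of (1.1), with coefficients that are Laurent series in $\lambda^{1/2}$. The base points are $A_\pm\log u+b_\pm+\sigma_{\pm,0}$, the first of them continued along $\ell$. Equation (5.4) and $\widetilde{\mathcal C}_+=\mathcal C_-$ give the second identity at $q=-z\widetilde r_+1$. By (D2), both sides are coefficientwise rational in $q$ with the same Taylor series there, so they agree identically.

We now remove $\lambda$. Conjugate by $\zeta^{z\partial_z+\deg}$ with $\zeta=\lambda^2$, and rescale $s$ and $y$ accordingly. By (1.3) and Proposition 6.1, this preserves (1.1) and fixes $U$. It multiplies the degree $k$ part of each base point by $\lambda^{2k-2}$. By Lemma 5.2, that part had $\lambda$-order at least $1-k$. The new base points are therefore regular at $\lambda=0$, with values $t_\pm$. By (D1), all Taylor coefficients of $M_\pm$ and $\mathcal A_\pm$ at these points are regular too.

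At $y=s=0$, the unitary operator $R_0=M_-^{-1}UM_+$ is then regular at $\lambda=0$, as is its inverse. The recursive Birkhoff factorization used in Proposition 5.4 shows that $R(s)$ and $\varphi(s)$ are regular. Set $\lambda=0$ in the first identity.

Now $R_0$ preserves degree, so $R_01$ is a scalar multiple of $1$. Since $R_0$ is unitary and commutes with the point class of $Z$, this scalar is $\pm1$. By (D2) we may therefore set $\lambda=0$ in the second identity as well.

Changing the signs of $U$ and $R$ if necessary, which (D2) permits, we have $R_01=1$. For degree reasons $U1$ is a scalar plus $O(z^{-1})$. Multiplying $UM_+1=M_-1$ by the point class shows that the scalar is $1$.

Finally, (1.2) gives $R|_{z=0}\circ(v\star)=(d\varphi(v)\star)\circ R|_{z=0}$. Applying this to $1$ gives $d\varphi=R_0|_{z=0}$ at $y=s=0$. So $\varphi$ is invertible.

**Part (3).** We vary the embedding of $K$. Fix a GW function $\Phi$ of $X_+$ or $X_-$.

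A power series solution of (5.3) is defined over a finitely generated field, because $k-B(0)$ is invertible for large integers $k$. So $e$, $\gamma_\pm$, the $\kappa^d$ and $\Phi(\gamma)$ are defined over a finitely generated subfield of $K$. Regard it as the function field of a variety over $\mathbb Q$. Our embedding is a smooth complex point $o$ of that variety.

The systems and their solutions depend holomorphically on a point $o'$ near $o$. We obtain families $\gamma_\pm(o',u)$ such that $\Phi(\gamma(o',u))$ is holomorphic near $(o,0)$ and continues along our paths.

We claim that these families have generically full rank in $H^2_{CR}$. Here we work modulo untwisted classes vanishing on all curves, on which $\Phi$ does not depend.

For $\xi\in H^2(W,\mathbb Q)$, the derivation $\xi\kappa\partial_\kappa$ of $K$ defines a tangent vector at $o$. The derivative of $\gamma_\pm$ along it is
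$$v_\pm(\xi)=\xi|_{X_\pm}+\xi\kappa\partial_\kappa\sigma_{\pm,0}^{(1)}\big|_{\lambda=0}.$$
The open set $\operatorname{Tot}(N_+)\subset W$ has pure cohomology, so $H^*(W)\to H^*(X_+)$ is surjective by Deligne's theory of weights. Since $X_+$ is a variety, the $v_+(\xi)$ span $H^2_{CR}(X_+)$ at $u=0$.

By (3.2), the operator $r_-(0)\widetilde r_+(0)^*$ at the origin intertwines multiplication by the classes $i^*\xi+\xi\kappa\partial_\kappa\sigma^\circ$ on the two sides. It therefore intertwines their nilpotent parts. Rescale as in Part (2), divide by $\zeta$, set $\lambda=0$, and apply the result to $1$. We get
$$R_0(0)\,\widetilde v_+(\xi)=v_-(\xi).$$
So the $v_-(\xi)$ span for general $u$, which proves the claim.

We use the following theorem [EH]: a formal power series converges if its composite with a holomorphic map germ of generically full rank converges. To apply it, take exponential coordinates for a rational basis of integral ample classes whose cone contains $A_\pm$ in its interior, and pass to a root of $u$. Together with the twisted coordinates, these make $\gamma_\pm$ a holomorphic germ sending $(o,0)$ to $0$. Hence $\Phi$ converges.

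The Jacobian minors just found lie in $\mathscr E$ by (3.2), and they do not depend on $\Phi$. Include their numerators in $e$, and choose $\Delta$ and $\ell$ accordingly. The families are then submersions along our paths, so $\Phi$ continues as a holomorphic function of all its variables. ∎

## 8. Proofs of the corollaries

**Corollary B.** The graded isomorphism $R_0(0)$ commutes with the given ample class, so hard Lefschetz holds on both sides. We now argue as in [CIT].

The map $U|_{z=1}$ commutes with that class, so it preserves its weight filtrations. These are the filtrations by degree. Since $U$ is homogeneous,
$$U=U_0+U_1z^{-1}+\cdots.$$
Then $R=M_-^{-1}UM_+=U_0+O(z^{-1})$ is also a power series in $z$. Hence $R=U_0$, and all edge terms vanish. Applying (1.1) to $1$ and comparing coefficients of $z^{-1}$ shows that the change of variables is $t\mapsto U_0t-U_11$.

Hard Lefschetz holds for semismall resolutions by [dCM]. A flop of smooth varieties is semismall in the sense needed here whenever its contraction satisfies the usual fibre dimension bound, and it is to such flops that the statement applies. Arbitrary flops are covered by Theorem A. Under the age condition, hard Lefschetz holds for $\mathcal X$ because it holds on each sector.

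Take $X_+=Y$ and $X_-=\mathcal X$. Then $A_-\log u+b_-$ comes from $Z$, so subtracting it from both paths only rescales $y$. The new $\gamma_-(u)$ tends to $0$ as $u\to0$. By Theorem A(3), the GW functions of $\mathcal X$ are holomorphic along this path and at $0$. Hence those of $Y$ continue to $c=U_0^{-1}U_11$. Equality of the stable correlators there is the asserted equality of potentials. ∎

**Corollary C.** On a symplectic orbifold the age of a sector is half its codimension, so Corollary B applies. The symplectic form extends to $Y$, where it is nondegenerate by crepancy. Therefore the invariants of $Y$ in nonzero curve classes vanish [KL]. At $y=s=0$, the genus zero three-point identity says that the graded isometry $U_0$ carries the cup product to the Chen–Ruan product. ∎

**Scope of Corollary B for flops.** In its statement, "flop" must be read as "flop whose contraction is semismall". This includes all threefold flops and all ordinary flops. For other flops we claim only Theorem A.
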